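\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\NN}{{\mathsf N}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Kernels bounded on uniformly rectifiable sets]{A characterization of the kernels whose singular integrals are bounded on uniformly rectifiable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the continuous odd homogeneous kernels for which the Coifman--McIntosh--Meyer theorem on Lipschitz curves holds. The condition is that the squared oscillation of the kernel be dominated by the defect in the triangle inequality of some norm. In the plane this means that the angular part belongs to $W^{1,2}$. The same condition implies $L^2$ estimates for the variation on uniformly rectifiable sets of any dimension. In particular, one bounded derivative of the kernel is enough, and no weaker modulus of continuity is. We also show that the Calder\'on commutators of a real $1$-Lipschitz function are bounded independently of their order.
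\end{abstract}
\maketitle

\section{Introduction}

The purpose of this article is to find out which odd kernels give bounded singular integrals, and bounded variation operators, on all uniformly rectifiable sets.

Let $1\le n<d$ be integers. Given an odd kernel $K:\R^d\setminus\{0\}\to\R$ and a Radon measure $\mu$, put
$$T^\mu_\epsilon f(x)=T_\epsilon(f\mu)(x)=\int_{|x-y|>\epsilon}K(x-y)f(y)\,d\mu(y).$$
We say that $T^\mu$ is bounded in $L^2(\mu)$ if the operators $T^\mu_\epsilon$ are bounded uniformly in $\epsilon$. For a function $u$ defined on a subset of $\R$, let $V_\rho(u)$ be the supremum of $(\sum_m|u(\epsilon_m)-u(\epsilon_{m+1})|^\rho)^{1/\rho}$ over all monotone sequences. The $\rho$-variation operator is
$$(\VV_\rho\circ\TT^\mu)f(x)=V_\rho\big(\epsilon\mapsto T^\mu_\epsilon f(x)\big).$$
The measure $\mu$ is uniformly $n$-rectifiable if, for all $x\in\supp\mu$ and $0<r\le\diam(\supp\mu)$, one has $\mu(B(x,r))\approx r^n$ and a fixed proportion of this mass lies in the image of an $n$-dimensional ball of radius $r$ under a map with uniformly bounded Lipschitz constant.

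Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega:S^{d-1}\to\R$ be odd and continuous, and set $K_n(x)=\Omega(x/|x|)\,|x|^{-n}$. The following are equivalent:
\begin{itemize}
\item[$(a)$] there is a norm $\NN$ on $\R^d$ such that
$$|\Omega(u)-\Omega(v)|^2\le\NN(u)+\NN(v)-\NN(u+v)\quad\text{for all }u,v\in S^{d-1};$$
\item[$(b)$] for all $1\le n<d$, all $\rho>2$ and every uniformly $n$-rectifiable measure $\mu$, the operator $\VV_\rho\circ\TT^\mu$ with kernel $K_n$ is bounded in $L^2(\mu)$;
\item[$(c)$] the operator $T^\mu$ with kernel $K_1$ is bounded in $L^2(\mu)$ whenever $\mu$ is arc length on a one-dimensional Lipschitz graph.
\end{itemize}
If $d=2$, these conditions hold if and only if $\Omega\in W^{1,2}(S^1)$.
\end{theorem}

The boundedness of smooth odd singular integrals on Lipschitz graphs comes from the work of Calder\'on \cite{Ca} and of Coifman, McIntosh and Meyer \cite{CMM}. David \cite{Da} extended it to uniformly rectifiable sets. The problem has two sides: which sets, and which kernels. The first has received most of the attention. David and Semmes \cite{DS1} proved that the smooth odd kernels characterize uniform rectifiability among AD regular measures. The Riesz kernel alone suffices if $n=1$ \cite{MMV} or $n=d-1$ \cite{NToV}, and a proof for the other codimensions has been announced in \cite{O}.

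On the side of the kernels, as far as we know, only sufficient conditions were available. Tolsa \cite{To1} reduced the hypothesis for $L^2$ boundedness to $|\nabla^jK(x)|\lesssim|x|^{-n-j}$ for $j=0,1,2$. Under this hypothesis Mas and Tolsa obtained the $L^2$ estimate for the variation \cite{MT1}, and later the $L^p$ and weak-$L^1$ estimates \cite{MT2}. They point out in \cite{MT2} that the bound on the second derivatives is the customary assumption in this subject, although Calder\'on--Zygmund theory itself needs much less.

The sufficiency in Theorem \ref{main} does not require homogeneity. For a sublinear function $\NN$ on $\R^d$ write
$$e_\NN(x,y)=\NN(x)+\NN(y)-\NN(x+y).$$
We call an odd kernel $K$ \emph{admissible} if there is a norm $\NN$ such that
\begin{equation}\label{adm}
|K(x)|\le\frac C{|x|^n},\qquad
|K(x)-K(y)|^2\le\frac{e_\NN(x,y)}{|x|^{2n+1}}+C\,\frac{|x-y|^2}{|x|^{2n+2}}\quad\text{if }|x-y|\le\frac{|x|}2.
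\end{equation}

\begin{theorem}\label{suff}
Let $\mu$ be uniformly $n$-rectifiable, let $K$ be admissible and let $\rho>2$. Then $\VV_\rho\circ\TT^\mu$ is bounded in $L^2(\mu)$. If moreover $K$ is locally Lipschitz with $|\nabla K(x)|\lesssim|x|^{-n-1}$, then it is bounded in $L^p(\mu)$ for $1<p<\infty$, and from finite measures to $L^{1,\infty}(\mu)$.
\end{theorem}

Thus the second derivatives can be removed from the results of \cite{To1,MT1,MT2} quoted above. The first derivative cannot be weakened, in any dimension.

\begin{corollary}\label{modulus}
Fix $1\le n<d$ and a concave modulus of continuity $w$. The following are equivalent:
\begin{itemize}
\item[$(a)$] $w(t)=O(t)$ as $t\to0$;
\item[$(b)$] for every odd $\Omega$ with modulus of continuity $O(w)$, the singular integral with kernel $K_n$ is $L^2$ bounded on every $n$-dimensional Lipschitz graph.
\end{itemize}
\end{corollary}

In particular, there are odd homogeneous Calder\'on--Zygmund kernels, H\"older continuous of every order less than one, whose singular integrals are unbounded on a Lipschitz graph. We do not claim that condition $(a)$ of Theorem \ref{main} is necessary for an individual kernel when only one dimension $n\geq2$ is considered. That question is left open.

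The proof of Theorem \ref{suff} rests on an elementary inequality for convex functions, Lemma \ref{key}. No expansion of the kernel in series is used. The splitting into short and long variations and the comparison with a martingale follow \cite{CJRW,JSW}, and the treatment of sharp truncations by means of a corona decomposition follows \cite{MT1,MT2}. For the converse we build curves from martingales by superposing sawtooth functions at distant scales. Curves of this kind were used by David to bound the norm of the Cauchy integral from below (see \cite{Mu}). The norm $\NN$ is obtained from the value function of an extremal problem, as in Burkholder's method \cite{Bu}.

Finally we consider the Calder\'on commutators
$$C_{A,N}f(x)=\operatorname{p.v.}\int_\R\Big(\frac{A(x)-A(y)}{x-y}\Big)^N\frac{f(y)}{x-y}\,dy,$$
through which the smoothness of the kernel enters in the classical approach. When $\|A'\|_\infty\le1$, their norms were shown to be $O(N^4)$ in \cite{CMM} and $O(N^{1+\delta})$ by Christ and Journ\'e \cite{CJ}. A linear bound has been stated by Mateu and Verdera (see \cite{Ve}). For real $A$ there is in fact no growth. The proof is independent of the rest of the paper.

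\begin{theorem}\label{comm}
There is an absolute constant $C$ such that $\|C_{A,N}\|_{L^2\to L^2}\le C\|A'\|_\infty^N$ for all $N\geq1$ and all Lipschitz functions $A:\R\to\R$.
\end{theorem}

\section{Preliminaries and auxiliary results}

\subsection{Notation and terminology}
We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $n$, $d$, $\rho$,  the kernel and the constants of the measure. We set $r_k=2^{-k}$.

Two properties of $e_\NN$ follow from the triangle inequality. First, $e_\NN(sx,ty)$ is non-decreasing in $s,t>0$, so that
\begin{equation}\label{mono}
\min(s,t)\,e_\NN(x,y)\le e_\NN(sx,ty)\le\max(s,t)\,e_\NN(x,y).
\end{equation}
Second, $e_\NN(x,y)\le\NN(x-y)$ if $\NN$ is a norm. Hence an admissible kernel is a standard Calder\'on--Zygmund kernel:
\begin{equation}\label{holder}
|K(x)-K(y)|\lesssim|x-y|^{1/2}|x|^{-n-1/2}\qquad\text{if }|x-y|\le|x|/2.
\end{equation}

For a signed measure $\nu$, the short variation at scale $r_k$ is
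$$S_k\nu(x)=V_2\big([r_k/2,r_k]\ni\epsilon\mapsto T_\epsilon\nu(x)\big).$$
It is sublinear in $\nu$ and only involves $\nu$ on $\overline B(x,r_k)$, so it makes sense for locally finite measures. We have
\begin{equation}\label{triv}
S_k\nu(x)\lesssim r_k^{-n}\,|\nu|(\overline B(x,r_k)).
\end{equation}

If $\Gamma$ is the graph of a Lipschitz map $A:\R^n\to\R^{d-n}$, we write $\widetilde p=(p,A(p))$, and we denote by $\sigma$ the image of Lebesgue measure under $p\mapsto\widetilde p$.

\subsection{Dyadic lattices}\label{lattice}
Let $\mu$ be uniformly $n$-rectifiable. After adding the surface measure of an $n$-plane which meets $\supp\mu$, we may assume that the support is unbounded. We use David's lattice $\DD=\bigcup_k\DD_k$, see \cite{Da,DS2}. The families $\DD_k$ are nested partitions of $\supp\mu$. Each $Q\in\DD_k$ has side length $\ell(Q)=r_k$, and satisfies $\diam Q\le r_k$ and $\mu(Q)\approx r_k^n$.

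The cubes have small boundaries: for some $\gamma>0$, the points within distance $tr_k$ of both $Q$ and $\supp\mu\setminus Q$ have measure $\lesssim t^\gamma\mu(Q)$. Moreover, for some fixed $0<\theta\le1/100$, each $Q$ has a center $z_Q\in Q$ with
\begin{equation}\label{center}
\dist(z_Q,\supp\mu\setminus Q)\geq4\theta\ell(Q).
\end{equation}
We denote by $m_Qf$ the $\mu$-mean of $f$ on $Q$, and by $\E_k$ the conditional expectation given $\DD_k$.

\subsection{The corona decomposition}\label{corona}
A family $\mathcal C\subset\DD$ is Carleson if $\sum_{Q\in\mathcal C,\,Q\subset R}\mu(Q)\lesssim\mu(R)$ for every $R\in\DD$. By \cite{DS1,DS2}, after removing a Carleson family, $\DD$ splits into disjoint trees $\mathcal S$ with the following properties.

Each tree has a top cube $Q_{\mathcal S}$, and contains all cubes lying between one of its elements and $Q_{\mathcal S}$. If $Q\in\mathcal S$, then either all the children of $Q$ are in $\mathcal S$ or none is. There is a graph $\Gamma_{\mathcal S}$, with Lipschitz constant at most $1/100$, such that $\dist(x,\Gamma_{\mathcal S})\le\theta\ell(Q)$ whenever $x\in Q\in\mathcal S$.

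We call $Q\in\mathcal S$ \emph{inner} if $\mathcal S$ contains every cube of side length $\ell(Q)/2$ within distance $2\ell(Q)$ of $Q$. The cubes of $\DD$ that are not inner form a Carleson family, by \cite[Part I, (3.28)]{DS2}; see also \cite[Section 2]{MT2}. Minimal cubes of trees are not inner.

\subsection{Auxiliary results}
We will use the following known theorems.

\smallskip\noindent
(A) \emph{Carleson embedding.} If $a_Q\geq0$ and $\sum_{Q\subset R}a_Q\lesssim\mu(R)$ for all $R$, then $\sum_Qa_Q|m_Qf|^2\lesssim\|f\|^2_{L^2(\mu)}$. The same holds for the usual dyadic cubes of $\R^n$.

\smallskip\noindent
(B) \emph{The $T1$ theorem} \cite{DJ}. An antisymmetric standard kernel on $\R^n$ defines an $L^2$ bounded operator if $\int_D|T_\epsilon\chi_D|^2\lesssim|D|$ for all cubes $D$ and all $\epsilon>0$.

\smallskip\noindent
(C) \emph{Big pieces.} If a standard kernel gives $L^2$ bounded operators on all $n$-dimensional Lipschitz graphs, with bounds depending only on the Lipschitz constant, then it does so for all uniformly $n$-rectifiable measures. Indeed, uniformly rectifiable sets have big pieces of sets with big pieces of Lipschitz graphs \cite{AS,BHH}, and one applies David's good-$\lambda$ theorem twice (\cite{Da}; see \cite[Chapter 2]{To2}).

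\smallskip\noindent
(D) \emph{L\'epingle's inequality} \cite{Le}. If $\rho>2$, then $\|V_\rho(k\mapsto\E_kh)\|_{L^2(\mu)}\lesssim\|h\|_{L^2(\mu)}$.

\smallskip
The next lemma is the heart of the sufficiency. For a convex function $\Phi$ we put
$$\delta\Phi(a,b)=\Phi(a)+\Phi(b)-2\Phi\big(\tfrac{a+b}2\big).$$

\begin{lemma}\label{key}
Let $B$ be a closed Euclidean ball centered at $0$, and let $\Phi\geq0$ be bounded and convex on $B$, with $\Phi(0)=0$. Let $F_r(a)$ be a bounded Borel function of $(r,a)\in(0,\infty)\times B$ such that
$$|F_r(a)-F_r(b)|^2\le\delta\Phi(a,b)\qquad\text{for all }r>0,\ a,b\in B.$$
Given a compactly supported measurable function $\alpha:\R\to B$, set
$$m_r(x)=\frac1r\int_x^{x+r}\alpha,\qquad g_r(x)=F_r(m_r(x-r))-F_r(m_r(x)),\qquad I_0=\int\Phi(\alpha)\,dx.$$
Then, with absolute constants,
$$\int_0^\infty\|g_r\|_2^2\,\frac{dr}r+\sup_{0<\epsilon<R}\Big\|\int_\epsilon^Rg_r\,\frac{dr}r\Big\|_2^2\lesssim I_0.$$
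\end{lemma}

\begin{proof}
Let $I(r)=\int\Phi(m_r)\,dx$. Jensen's inequality gives $0\le I(r)\le I_0$. Therefore, for all $\lambda,\lambda'>0$,
\begin{equation}\label{frullani}
\int_\epsilon^R\big(I(\lambda r)-I(\lambda'r)\big)\frac{dr}r\le I_0\,|\log(\lambda'/\lambda)|.
\end{equation}
Put $h=\lambda r$. Cutting the interval $[x,x+r+h]$ either at $x+r$ or at $x+h$, we find
$$(1+\lambda)\,m_{r+h}(x)=\frac{m_r(x)+m_r(x+h)}2+\lambda\,\frac{m_h(x)+m_h(x+r)}2.$$
By convexity,
$$\int\Phi\Big(\frac{m_r(x)+m_r(x+h)}2\Big)dx\geq(1+\lambda)I(r+h)-\lambda I(h).$$
Let $f_r=F_r(m_r)-F_r(0)$, which is bounded and compactly supported. The hypothesis on $F_r$ yields
$$\tfrac12\|f_r(\cdot+h)-f_r\|_2^2\le\big(I(r)-I(r+h)\big)+\lambda\big(I(h)-I(r+h)\big).$$
From \eqref{frullani} we conclude that
\begin{equation}\label{shift}
\int_0^\infty\|f_r(\cdot+\lambda r)-f_r\|_2^2\,\frac{dr}r\le2I_0\big(\log(1+\lambda)+\lambda\log(1+1/\lambda)\big).
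\end{equation}
The case $\lambda=1$ is the first estimate of the lemma.

Integrating \eqref{shift} against $\lambda^{-3/2}\,d\lambda$ and using Plancherel's theorem, we get
$$\int_\R\int_0^\infty|r\xi|^{1/2}\,|\widehat{f_r}(\xi)|^2\,\frac{dr}r\,d\xi\lesssim I_0.$$
Now $\widehat{g_r}(\xi)=(e^{-ir\xi}-1)\widehat{f_r}(\xi)$, and $\int_0^\infty|e^{-ir\xi}-1|^2|r\xi|^{-1/2}\,dr/r$ is a finite constant for $\xi\neq0$. The second estimate follows from the Cauchy--Schwarz inequality in $r$.
\end{proof}

\section{$\VV_\rho\circ\TT^\mu:L^2(\mu)\to L^2(\mu)$ is a bounded operator}

In this section we prove Theorem \ref{suff}. Throughout, $K$ is admissible and $\mu$ is uniformly $n$-rectifiable.

\subsection{Boundedness of $T^\mu$}\label{sbound}
Let $\Gamma$ be the graph of a Lipschitz map $A$. In this subsection the constants may depend on its Lipschitz constant $L$. For $\omega\in S^{n-1}$ and $|a|\le L$, set $F_{r,\omega}(a)=r^nK(r\omega,ra)$. By \eqref{adm},
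$$|F_{r,\omega}(a)-F_{r,\omega}(b)|^2\le\delta\Phi_\omega(a,b),\qquad\text{where }\Phi_\omega(a)=\NN(\omega,a)+C|a|^2.$$
For $|a-b|>1/2$ this follows from the size condition, if $C$ is large. Subtracting a supporting affine function, we may assume that $\Phi_\omega\geq\Phi_\omega(0)=0$. Define
$$g(p,r,\omega)=F_{r,\omega}\Big(\frac{A(p)-A(p-r\omega)}r\Big)-F_{r,\omega}\Big(\frac{A(p+r\omega)-A(p)}r\Big).$$
Since $K$ is odd, polar coordinates give
$$\int_{\epsilon<|p-q|<R}K(\widetilde p-\widetilde q)\,dq=\frac12\int_{S^{n-1}}\int_\epsilon^Rg(p,r,\omega)\,\frac{dr}r\,d\omega.$$

Let $D\subset\R^n$ be a cube with diameter $R$. On each line with direction $\omega$ that meets $D$, we apply Lemma \ref{key}. We take for $\alpha$ the derivative of $A$ along the line at the points within distance $R$ of $D$, and zero elsewhere. Then $I_0\lesssim R$. Integrating over the lines we obtain, uniformly in $\omega$ and $\epsilon<R$,
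\begin{equation}\label{carl}
\int_D\int_0^R|g(p,r,\omega)|^2\,\frac{dr}r\,dp+\int_D\Big|\int_\epsilon^Rg(p,r,\omega)\,\frac{dr}r\Big|^2dp\lesssim|D|.
\end{equation}
For $p\in D$, the integral of $|K(\widetilde p-\widetilde q)|$ over $B(p,R)\setminus D$ is $\lesssim\log(R/\dist(p,\partial D))$. Hence the kernel $K(\widetilde p-\widetilde q)$ satisfies the hypothesis of (B). Truncating by $|p-q|$ or by $|\widetilde p-\widetilde q|$ gives operators whose difference is dominated by the maximal function. Thus $T^\sigma$ is bounded in $L^2(\sigma)$, and by (C), $T^\mu$ is bounded in $L^2(\mu)$.

\subsection{The short variation}
In the next two lemmas, $\Gamma$ is a graph with Lipschitz constant at most $1/100$.

\begin{lemma}\label{meanzero}
Let $\ell\le r=r_k$ and $\dist(x,\Gamma)\le r/100$. Let $z_i\in\Gamma$ be points such that the balls $B(z_i,\ell)$ have bounded overlap. Let $\nu_i$ be measures supported in $B(z_i,C\ell)$, with total mass zero and $\|\nu_i\|\le c_i\ell^n$. Then
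$$S_k\Big(\sum_i\nu_i\Big)(x)\lesssim\Big(\frac\ell r\Big)^{1/3}\Big(\frac{\ell^n}{r^n}\sum_{|z_i-x|\le C'r}c_i^{3/2}\Big)^{2/3}\lesssim\Big(\frac\ell r\Big)^{1/3}\Big(\frac{\ell^n}{r^n}\sum_{|z_i-x|\le C'r}c_i^{2}\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
The sums have $O((r/\ell)^n)$ terms, so the second inequality is H\"older's. By \eqref{triv} we may assume that $\ell/r$ is small. Then only the indices with $r/4\le|z_i-x|\le2r$ matter.

Replace $K(x-y)$ by $K(x-z_i)$ on the support of $\nu_i$. By \eqref{holder}, the error has total variation in $\epsilon$ at most $C(\ell/r)^{1/2}(\ell/r)^n\sum c_i$, which is acceptable. We are left with $\sum_ju_j$, where
$$u_j(\epsilon)=\sum_{i\in J_j}K(x-z_i)\,\nu_i(\{y:|x-y|>\epsilon\}),\qquad J_j=\{i:j\ell\le|x-z_i|<(j+1)\ell\}.$$
Since $\nu_i$ has mass zero, $u_j$ vanishes for $|\epsilon-j\ell|>(C+1)\ell$. Thus a bounded number of the $u_j$ contribute to each increment of the sum, and
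$$V_2\Big(\sum_ju_j\Big)\lesssim\Big(\sum_jV_1(u_j)^2\Big)^{1/2}\le\Big(\sum_jV_1(u_j)^{3/2}\Big)^{2/3}.$$

Write $x=(p,v)$, so that $|v-A(p)|\le r/50$. Along a ray in $\R^n$ issuing from $p$, the function $q\mapsto|x-\widetilde q|$ increases at a rate $\gtrsim1$ once it exceeds $r/5$. Therefore an annulus centered at $x$, with width $3\ell$ and radii in $[r/5,3r]$, has $\sigma$-measure $\lesssim\ell r^{n-1}$. It follows that $\#J_j\lesssim(r/\ell)^{n-1}$. By H\"older's inequality,
$$V_1(u_j)^{3/2}\lesssim\Big(\frac{\ell^n}{r^n}\sum_{i\in J_j}c_i\Big)^{3/2}\lesssim\Big(\frac\ell r\Big)^{n+1/2}\sum_{i\in J_j}c_i^{3/2}.$$
Summing in $j$ finishes the proof.
\end{proof}

\begin{lemma}\label{graph}
For $f\in L^2(\sigma)$ we have $\sum_k\|S_k(f\sigma)\|^2_{L^2(\sigma)}\lesssim\|f\|^2_{L^2(\sigma)}$.
\end{lemma}

\begin{proof}
We identify $\Gamma$ with $\R^n$. Let $E_k$ be the average over the usual dyadic cubes of side $r_k$, and let $\Delta_j=E_{j+1}-E_j$. For fixed $p$ and $k$,
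\begin{equation}\label{haar}
f-E_kf(p)=\sum_{j\geq k}\Delta_jf+\sum_{j<k}\big(\Delta_jf-\Delta_jf(p)\big).
\end{equation}
We apply $S_k(\,\cdot\,\sigma)(\widetilde p)$ to each term and take the $L^2$ norm in $p$. For $j\geq k$, Lemma \ref{meanzero} gives the bound $C2^{-(j-k)/3}\|\Delta_jf\|_2$. For $j<k$, the result vanishes unless $p$ is within distance $r_k$ of the boundary of its dyadic cube of side $r_{j+1}$. By \eqref{triv} we get the bound $C2^{-(k-j)/2}\|\Delta_jf\|_2$.

By Young's inequality, the right hand side of \eqref{haar} therefore contributes at most $C\|f\|_2^2$. The remaining term is $|E_kf(p)|\,S_k\sigma(\widetilde p)$. It is controlled by (A) and the following claim.
\end{proof}

\begin{claim}\label{claim}
For every dyadic cube $D\subset\R^n$, $\ \sum_{r_k\le\ell(D)}\int_DS_k\sigma(\widetilde p)^2\,dp\lesssim|D|$.
\end{claim}

\begin{proof}
Fix $p$, $\omega$ and $r=r_k$. Put $y_\pm(s)=(p\pm s\omega,A(p\pm s\omega))$. The functions $d_\pm(s)=|y_\pm(s)-\widetilde p|$ have derivatives in $[1/2,2]$. Their inverses $s_\pm$ map $[r/2,r]$ into $[r/4,r]$. Let $G(s)=s^{n-1}K(y_+(s)-\widetilde p)$. Up to a term independent of $\epsilon$, $T_\epsilon\sigma(\widetilde p)$ is one half of the integral in $\omega$ of
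$$\int_{s_-(\epsilon)}^rg(p,s,\omega)\,\frac{ds}s+u(\epsilon),\qquad\text{where }u(\epsilon)=\int_{s_-(\epsilon)}^{s_+(\epsilon)}G(s)\,ds.$$
The first summand has total variation at most $\int_{r/4}^r|g|\,ds/s$, so \eqref{carl} takes care of it.

Write $u=(s_+-s_-)\overline G$, where $\overline G=\int_0^1G((1-t)s_-+ts_+)\,dt$. By \eqref{holder} we have $|\overline G|\lesssim1/r$ and $|\overline G(\epsilon)-\overline G(\epsilon')|\lesssim r^{-3/2}|\epsilon-\epsilon'|^{1/2}$. In particular $V_2(\overline G)\lesssim1/r$. Hence
$$V_2(u)\lesssim r^{-1}\big(V_2(s_+-s_-)+\sup|s_+-s_-|\big).$$

Let $\alpha$ be the cut-off derivative of $A$ on the line $p+\R\omega$, as in Subsection \ref{sbound}, and let $t$ be the coordinate of $p$ on this line. Using the one-dimensional dyadic averages, set
$$M=E_k\alpha(t),\qquad h(s)=\int_t^{t+s}(\alpha-M)\quad\text{for }|s|\le r.$$
Then $d_\pm(s)=cs+\psi(s,\pm h(\pm s))$, where $c=|(1,M)|$ and $\psi(s,z)=|(s,sM+z)|-cs$. It follows that
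$$c\,(s_+-s_-)=\psi(s_-,-h(-s_-))-\psi(s_+,h(s_+)).$$
We have $|\psi|\le|z|$, $|\nabla_z\psi|\le1$ and $|\partial_s\psi|\lesssim|z|/s$. Since $h(0)=0$ and the functions $s_\pm$ are monotone, we deduce that $V_2(u)\lesssim V_2(h)/r$.

Now decompose $\alpha-M$ as in \eqref{haar}, and let $h_j$ be the corresponding parts of $h$. For $j\geq k$, the function $\Delta_j\alpha$ has a primitive that vanishes on $r_j\Z$, so
$$V_2(h_j)^2\lesssim r_j\int_{t-2r}^{t+2r}|\Delta_j\alpha|^2.$$
For $j<k$, $h_j$ vanishes unless $t$ is within distance $r$ of $r_{j+1}\Z$. In that case $V_1(h_j)/r$ is controlled by the values of $|\Delta_j\alpha|$ on the neighboring dyadic intervals of length $r_{j+1}$. In both cases,
$$\|V_2(h_j)/r\|_{L^2(dt)}\lesssim2^{-|j-k|/2}\|\Delta_j\alpha\|_2.$$
Therefore $\sum_k\|V_2(h)/r_k\|_{L^2(dt)}^2\lesssim\|\alpha\|_2^2\lesssim\ell(D)$. We conclude by integrating over the lines and over $\omega$.
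\end{proof}

\begin{lemma}\label{short}
For $f\in L^2(\mu)$ we have $\sum_k\|S_k(f\mu)\|^2_{L^2(\mu)}\lesssim\|f\|^2_{L^2(\mu)}$.
\end{lemma}

\begin{proof}
For $Q\in\DD_k$ write $S_Q=S_k$. We must bound $\sum_Q\int_QS_Q(f\mu)^2\,d\mu$. The cubes that are not inner are handled by \eqref{triv} and (A), applied to the maximal function of $f$.

Fix a tree $\mathcal S$, with graph $\Gamma$ and family of minimal cubes $\mathcal P$. The set $Z=Q_{\mathcal S}\setminus\bigcup_{P\in\mathcal P}P$ lies in $\Gamma$, so $\mu|_Z\lesssim\sigma$. We will show that
\begin{equation}\label{tree}
\sum_{Q\in\mathcal S\text{ inner}}\int_QS_Q(f\mu)^2\,d\mu\lesssim X:=\int_Z|f|^2\,d\mu+\sum_{P\in\mathcal P}(m_P|f|)^2\mu(P).
\end{equation}
The sets $Z$ of different trees are disjoint, and the minimal cubes form a Carleson family. Hence the lemma follows from \eqref{tree} and (A).

For $P\in\mathcal P$ let $B_P=\Gamma\cap B(z_P,2\theta\ell(P))$. We have $\sigma(B_P)\approx\mu(P)$, and these sets are pairwise disjoint by \eqref{center}. Define
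$$\nu_P=f\mu|_P-\frac{\int_Pf\,d\mu}{\sigma(B_P)}\,\sigma|_{B_P}.$$
Then $f\mu|_{Q_{\mathcal S}}=f_0\sigma+\sum_P\nu_P$, with $\|f_0\|^2_{L^2(\sigma)}\lesssim X$.

Let $Q\in\DD_k$ be an inner cube of $\mathcal S$ and let $x\in Q$. Then $\overline B(x,r_k)\cap\supp\mu\subset Q_{\mathcal S}$. If $P$ or $B_P$ meets $\overline B(x,r_k)$, then $\dist(P,Q)\le2r_k$ by \eqref{center}. This forces $\ell(P)<r_k$, because $Q$ is inner and $P$ is minimal. We apply Lemma \ref{meanzero} to the cubes $P$ of each generation, and then use the Cauchy--Schwarz inequality. This gives
$$\sum_{Q\text{ inner}}\int_QS_Q\Big(\sum_P\nu_P\Big)^2d\mu\lesssim\sum_k\sum_{P:\,\ell(P)<r_k}\Big(\frac{\ell(P)}{r_k}\Big)^{1/3}(m_P|f|)^2\mu(P)\lesssim X.$$

It remains to estimate $S_Q(f_0\sigma)$. The integrals over $Z$ are bounded by Lemma \ref{graph}. Let $x\in P\subset Q\in\DD_k$ and $x'\in B_P$. Moving the point of evaluation from $x$ to $x'$ amounts to translating $f_0\sigma$ by the vector $x'-x$, whose length is $\lesssim\ell(P)$. Cut $\Gamma$ into the pieces lying over the dyadic cubes of side $\ell(P)$. For each piece, the difference between the translated and the original measure has mass zero. So Lemma \ref{meanzero} yields
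$$S_k(f_0\sigma)(x)\le S_k(f_0\sigma)(x')+C\Big(\frac{\ell(P)}{r_k}\Big)^{1/3}\mathcal M(|f_0|^{3/2})(x')^{2/3},$$
where $\mathcal M$ is the maximal operator of $\sigma$. We square, sum over the $k$ with $r_k\geq\ell(P)$, integrate in $x\in P$, average in $x'\in B_P$, and sum in $P$. By Lemma \ref{graph} and the maximal theorem, the result is $\lesssim\|f_0\|^2_{L^2(\sigma)}$. This proves \eqref{tree}.
\end{proof}

\subsection{The long variation}
\begin{proof}[Proof of Theorem \ref{suff}]
Let $\varphi$ be smooth and non-decreasing, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Let $U_k$ be the operator with kernel $K(x)\varphi(2^k|x|)$. It is an average of the $T_\epsilon$ with $\epsilon\in[r_k/2,r_k]$. Consequently
$$(\VV_\rho\circ\TT^\mu)f\lesssim V_\rho\big(k\mapsto U_k(f\mu)\big)+\Big(\sum_kS_k(f\mu)^2\Big)^{1/2}.$$
The last term is bounded by Lemma \ref{short}.

Fix a large integer $J$. Put $W_j=U_{j+1}-U_j$ for $|j|\le J$, and $W_j=0$ otherwise. Note that $|W_j\nu|\le S_j\nu+S_{j+1}\nu$. Consider the linear operator
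$$\mathbf Wf=\Big(\sum_{j<k}W_j(f\mu)\Big)_{k\in\Z},$$
with values in a finite-dimensional space normed by $V_\rho$. Its norm $\Lambda$ on $L^2(\mu)$ is finite, and we need to bound it independently of $J$. Since $V_\rho\le V_1$, the kernel of $\mathbf W$ is standard, uniformly in $J$. The Calder\'on--Zygmund decomposition then shows that $\mathbf W$ has norm $\lesssim\Lambda+1$ on $L^{3/2}(\mu)$.

We will prove that $\mathbf W$ maps $L^\infty(\mu)$ to dyadic BMO with norm $\lesssim1$. Interpolating the estimates for the sharp maximal function of $\mathbf Wf$, and using the Fefferman--Stein inequality, we then get $\Lambda\lesssim(\Lambda+1)^{3/4}$. Thus $\Lambda\lesssim1$.

Let $R\in\DD_i$. By \eqref{holder}, the terms with $j<i$ have total oscillation $\lesssim\|f\|_\infty$ on $R$. Set $b_j=W_j(f\mu)$ for $j\geq i$, and $b_j=0$ for $j<i$. It suffices to check that
\begin{equation}\label{local}
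\int_RV_\rho\Big(k\mapsto\sum_{j<k}b_j\Big)\,d\mu\lesssim\|f\|_\infty\,\mu(R).
\end{equation}
By linearity we may assume that $1\le f\le2$. Then $f\mu$ is uniformly rectifiable, with comparable constants and the same lattice. Replacing $\mu$ by $f\mu$, we may thus assume that $f=1$.

Let $b=\sum_jb_j$. On $R$, these functions only depend on $\mu$ in a ball of radius $2\ell(R)$. By Subsection \ref{sbound} and Lemma \ref{short},
\begin{equation}\label{l2}
\int_R|b|^2\,d\mu+\sum_j\int_R|b_j|^2\,d\mu\lesssim\mu(R).
\end{equation}
For $k\geq i$ we write
$$\sum_{j<k}b_j=\E_kb+\sum_{l\in\Z}c_{k,l},\qquad
c_{k,l}=\begin{cases}b_{k+l}-\E_kb_{k+l},&l<0,\\-\E_kb_{k+l},&l\geq0.\end{cases}$$
The variation of $\E_kb$ on $R$ is controlled by (D) and \eqref{l2}.

For $l<0$ we have $|c_{k,l}|\lesssim2^{-|l|/2}$, by \eqref{holder}. For $l\geq0$ and $Q\in\DD_k$, antisymmetry gives $\int_QW_{k+l}(\chi_Q\mu)\,d\mu=0$. The small boundary property then implies $|c_{k,l}|\lesssim2^{-\gamma l}$. On the other hand, \eqref{l2} shows that $\sum_{k\geq i}\int_R|c_{k,l}|^2\,d\mu\lesssim\mu(R)$ for each $l$. As $\rho>2$, there is $c>0$ such that
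$$\int_R\sum_{k\geq i}|c_{k,l}|^\rho\,d\mu\lesssim2^{-c|l|}\mu(R).$$
The $\rho$-variation of a sequence is at most twice its $\ell^\rho$ norm. So H\"older's inequality and summation in $l$ give \eqref{local}. The $L^2$ estimate is proved.

The last assertion follows from \cite[Theorem 1.4]{MT2}. That theorem says that, for a uniformly rectifiable measure and a standard kernel with H\"older exponent $1$, the $L^2$ boundedness of $\VV_\rho\circ\TT^\mu$ implies its boundedness in $L^p$, $1<p<\infty$, and from finite measures to $L^{1,\infty}$.
\end{proof}

\section{The proof of Theorem \ref{main}}

If $(a)$ holds, then $K_n$ is admissible by \eqref{mono}, and $(b)$ follows from Theorem \ref{suff}. Since $|T^\mu_\epsilon f|\le(\VV_\rho\circ\TT^\mu)f$, $(b)$ implies $(c)$.

For the converse we work in charts. Given $1\le i\le d$ and $a\in\R^{d-1}$, let $F_i(a)$ be the value of $K_1$ at the point obtained by inserting a $1$ in the $i$-th place of $a$.

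\begin{lemma}\label{charts}
Suppose that for each $i$ there is a convex function $\Phi_i$ on the open ball $B_0=B(0,3\sqrt d)\subset\R^{d-1}$ such that $|F_i(a)-F_i(b)|^2\le\delta\Phi_i(a,b)$ in $B_0$. Then $(a)$ holds.
\end{lemma}

\begin{proof}
We describe the construction for $i=1$. On $B_1=\overline B(0,2\sqrt d)$, the function $\Phi_1$ is the supremum of a bounded family of affine functions $c+\xi\cdot a$. Let $\NN_1(x_1,x')$ be the supremum of the corresponding linear functions $cx_1+\xi\cdot x'$. It is sublinear on $\R^d$, and
$$e_{\NN_1}((1,a),(1,b))=\delta\Phi_1(a,b)\qquad\text{for }a,b\in B_1.$$
The function $\NN(x)=|x|+\sum_i(\NN_i(x)+\NN_i(-x))$ is a norm.

For unit vectors, $e_\NN(u,v)\geq2-|u+v|\geq|u-v|^2/4$. This settles the case in which $|u-v|\gtrsim1$. If $u$ and $v$ are close, by symmetry we may assume that $u_1,v_1\geq1/(2\sqrt d)$. Write $u=u_1(1,a)$ and $v=v_1(1,b)$. By \eqref{mono},
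$$|\Omega(u)-\Omega(v)|^2\lesssim|F_1(a)-F_1(b)|^2+|u-v|^2\lesssim e_\NN(u,v).$$
A multiple of $\NN$ therefore satisfies $(a)$.
\end{proof}

For Lipschitz functions $A:[0,1]\to\R^{d-1}$ and $h:[0,1]\to\R$, define
$$\mathcal B_{F,A}(h)=\frac12\int_0^1\!\!\int_0^1F\Big(\frac{A(x)-A(y)}{x-y}\Big)\frac{h(x)-h(y)}{x-y}\,dx\,dy.$$
When $F=F_1$, this is the limit of the truncated integrals of $K_1(\widetilde x-\widetilde y)h(x)$ over $[0,1]^2$.

\begin{lemma}\label{bellman}
Let $F$ be smooth on $\R^{d-1}$. Suppose that $|\mathcal B_{F,A}(h)|\le C_0\|h\|_2$ for all $h$ and all $A$ such that $A'$ takes values in $B_0$. Then there is a convex function $\Phi:B_0\to[-C_0^2,0]$ such that
$$|F(a)-F(b)|^2\le C\,\delta\Phi(a,b)\qquad\text{for }a,b\in B_0,$$
where $C$ is an absolute constant.
\end{lemma}

Let us finish the proof of the theorem before proving this lemma.

\begin{proof}[Proof of $(c)\Rightarrow(a)$]
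Let $F=F_i$. There is $C_0$ such that $|\mathcal B_{F,A}(h)|\le C_0\|h\|_2$ whenever $|A'|\le3\sqrt d+1$. Otherwise we could place translates of worse and worse examples on consecutive unit intervals, and obtain a single graph on which $(c)$ fails.

Let $\phi_\eta\geq0$ be a smooth approximate identity supported in the unit ball. Then
$$\mathcal B_{F*\phi_\eta,A}=\int\mathcal B_{F,A_c}\,\phi_\eta(c)\,dc,\qquad\text{where }A_c(x)=A(x)-cx.$$
So Lemma \ref{bellman} applies to $F*\phi_\eta$ with the constant $C_0$. The resulting convex functions are uniformly bounded, and a subsequence converges locally uniformly in $B_0$ as $\eta\to0$. Now apply Lemma \ref{charts}.
\end{proof}

\begin{proof}[The case $d=2$]
Since $\Omega$ is odd, it belongs to $W^{1,2}(S^1)$ if and only if $F_1,F_2\in W^{1,2}_{loc}(\R)$. Let $F=F_i$. If $(a)$ holds, then, as in Subsection \ref{sbound}, on each bounded interval we have $|F(a)-F(b)|^2\le\delta\Phi(a,b)$ with $\Phi$ convex and Lipschitz. Hence, on any bounded interval $I$ and for small $t$,
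$$\int_I|F(a+t)-F(a-t)|^2\,da\le\int_I\delta\Phi(a+t,a-t)\,da\lesssim t^2.$$
Thus $F\in W^{1,2}_{loc}$.

Conversely, let $H\in L^2(\R)$ be the non-centered maximal function of $F'\chi_{B_0}$, and take $\Phi$ with $\Phi''=4H^2$. For $a<b$ in $B_0$,
$$\delta\Phi(a,b)=\int_a^b\min(s-a,b-s)\,\Phi''(s)\,ds\geq(b-a)^2\inf_{(a,b)}H^2\geq|F(a)-F(b)|^2.$$
Lemma \ref{charts} gives $(a)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bellman}]
Let $\tau$ be the $2$-periodic function with $\tau(0)=0$, $\tau'=1$ on $(-\frac12,\frac12)$ and $\tau'=-1$ on $(\frac12,\frac32)$. Let $\nu$ be the image of the measure $\frac12\,dx\,dr$ on $[0,2]\times(0,\infty)$ under the map
$$s(x,r)=\frac{\tau(x+r)-\tau(x)}r.$$
It is symmetric, because $s(x+1,r)=-s(x,r)$. For fixed $r\le1$, the distribution of $s(\cdot,r)$ has mass $(1-r)/2$ at each of the points $\pm1$, and the rest is uniform on $[-1,1]$. For $r>1$ we have $|s|\le1/r$. It follows that
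\begin{equation}\label{nu}
\nu(\{1\})=\frac14,\qquad c_0=\int s^2\,d\nu<\infty,\qquad\int_{(0,1)}s\Big(\log\frac1{1-s}\Big)^{1/2}d\nu<\infty.
\end{equation}
Define
$$\mathcal L(m,v)=\int_{(0,1]}s\,\big(F(m+sv)-F(m-sv)\big)\,d\nu(s).$$

We consider finite martingales in $B_0$ of the form $m_j=m_{j-1}+\varepsilon_jv_j$, $1\le j\le J$. Here $m_0$ is constant, the $\varepsilon_j$ are independent symmetric signs, and $v_j$ is a function of $\varepsilon_1,\dots,\varepsilon_{j-1}$.

\begin{claim}\label{mart}
Every such martingale satisfies $\Sigma:=\E\sum_j\mathcal L(m_{j-1},v_j)^2\le C_0^2$.
\end{claim}

Assume the claim for now. Let $-\Phi(m)$ be the supremum of $\Sigma$ over the martingales with $m_0=m$. Taking $\pm v$ as the first step, and continuing with nearly optimal martingales, we get
\begin{equation}\label{conv}
2\mathcal L(m,v)^2\le\delta\Phi(m+v,m-v)\qquad\text{if }m\pm v\in B_0.
\end{equation}
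In particular $\Phi$ is bounded and midpoint convex, so it is convex.

Fix $m$ and $v$ with $m\pm v\in B_0$. Put $f(u)=F(m+uv)$ and $\phi(u)=\Phi(m+uv)$ for $|u|\le1$, and let $D=\delta\Phi(m+v,m-v)$. By \eqref{nu}, $\mathcal L(m+uv,tv)/t\to c_0f'(u)$ uniformly in $u$ as $t\to0$. Hence \eqref{conv} implies $2c_0^2|f'|^2\le\phi''$ in the sense of distributions on $(-1,1)$. Therefore
$$\int_{-1}^1(1-|u|)\,|f'(u)|^2\,du\le\frac D{2c_0^2}.$$
By the Cauchy--Schwarz inequality,
$$|f(s)-f(-s)|^2\le\frac D{c_0^2}\log\frac1{1-s}\qquad\text{for }0<s<1.$$
We now isolate the atom of $\nu$ at $1$:
$$\tfrac14\big(f(1)-f(-1)\big)=\mathcal L(m,v)-\int_{(0,1)}s\,\big(f(s)-f(-s)\big)\,d\nu(s).$$
By \eqref{conv} and \eqref{nu}, the right hand side is bounded by an absolute constant times $D^{1/2}$. This is the assertion of the lemma.
\end{proof}

\begin{proof}[Proof of Claim \ref{mart}]
Let $L$ be a large multiple of $4$. We realize the signs on $[0,1]$ as $\varepsilon_j(x)=\tau'(L^jx)$. The functions $m_{j-1}$, $v_j$ and $\mathcal L_j=\mathcal L(m_{j-1},v_j)$ are then constant on each interval $I=L^{-j}(2q,2q+2)$, $q\in\Z$, contained in $[0,1]$. We call these the periods of level $j$. Set
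$$A(x)=m_0x+\sum_{j=1}^JL^{-j}v_j(x)\,\tau(L^jx),\qquad h(x)=\sum_{j=1}^J\mathcal L_j(x)\,\tau(L^jx).$$
Both functions are Lipschitz, and $A'=m_J$ takes values in $B_0$. Since $\tau$ has mean zero, the terms of $h$ are asymptotically orthogonal as $L\to\infty$. Thus $\|h\|_2^2\to\Sigma/12$. We will show that $\mathcal B_{F,A}(h)\to\Sigma$, which proves the claim.

Let $I$ be a period of level $j$, and let $\tau_I(x)=\chi_I(x)\tau(L^jx)$. Translate and dilate the graph so that $I$ becomes $(0,2)$. Then $[0,1]$ becomes an interval $Y$, and $A$ becomes a function $A_I$ with $A_I(0)=0$. Write $\tau_0=\chi_{[0,2]}\tau$ and
$$k(x,y)=\frac1{x-y}\,F\Big(\frac{A_I(x)-A_I(y)}{x-y}\Big).$$
Since $\int\tau_0=0$,
\begin{equation}\label{pair}
\begin{split}
L^j\,\mathcal B_{F,A}(\tau_I)&=\frac12\iint_{(Y\cap[-1,3])^2}k(x,y)\big(\tau_0(x)-\tau_0(y)\big)\,dx\,dy\\
&\quad+\int_{Y\setminus[-1,3]}\int_0^2\big(k(x,y)-k(0,y)\big)\tau_0(x)\,dx\,dy.
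\end{split}
\end{equation}
The first integrand is bounded and the second is $O(|y|^{-2})$, uniformly in $L$ and $I$.

Fix $R>0$. Except for a proportion $O(R/L)$ of the periods $I$ of level $j$, we have $[-R,R]\subset Y$ and
$$A_I(x)=m_{j-1}x+v_j\tau(x)+O(1/L)\qquad\text{for }|x|\le R,$$
where $m_{j-1}$ and $v_j$ are evaluated on $I$. These take finitely many values, which do not depend on $L$. Let $L\to\infty$ and then $R\to\infty$. On average over $I$, the quantity \eqref{pair} differs by $o(1)$ from its value for $Y=\R$ and $A_I(x)=m_{j-1}x+v_j\tau(x)$. With $m=m_{j-1}$ and $v=v_j$, that value is
\begin{align*}
&\lim_{\substack{\epsilon\to0\\R\to\infty}}\int_\epsilon^R\int_0^2\tau(x)\big[F(m+s(x-r,r)v)-F(m+s(x,r)v)\big]\,dx\,\frac{dr}r\\
&\qquad=\lim_{\substack{\epsilon\to0\\R\to\infty}}\int_\epsilon^R\int_0^2s(x,r)\,F(m+s(x,r)v)\,dx\,dr=2\mathcal L(m,v).
\end{align*}
Here we used periodicity, and then the symmetry of $\nu$. Finally $|I|=2L^{-j}$ and $h=\sum_j\sum_I\mathcal L_j\tau_I$. Hence $\mathcal B_{F,A}(h)\to\sum_j\E\mathcal L_j^2=\Sigma$.
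\end{proof}

\begin{proof}[Proof of Corollary \ref{modulus}]
That $(a)$ implies $(b)$ is contained in Theorem \ref{suff}. Suppose that $(a)$ fails, so that $w(t)/t\to\infty$ as $t\to0$. For odd $k$, the functions $w(1/k)\cos k\vartheta$ are bounded in the Banach space $C^w(S^1)$ and unbounded in $W^{1,2}(S^1)$. By the closed graph theorem there is an odd function $\Omega_0\in C^w\setminus W^{1,2}$. By Theorem \ref{main}, the planar kernel $K_0(x')=\Omega_0(x'/|x'|)/|x'|$ gives an unbounded operator on some Lipschitz graph $\Gamma_0\subset\R^2$.

For $x=(x',x'')\in\R^2\times\R^{d-2}$, set
$$K(x)=\Omega_0(x'/|x'|)\,\frac{|x'|}{|x|^{n+1}}.$$
By the concavity of $w$, its angular part has modulus of continuity $O(w)$. Suppose that it gives a bounded operator on the Lipschitz graph $\Gamma_0\times\R^{n-1}\times\{0\}$. Test it on products of functions on $\Gamma_0$ with the characteristic function of a ball in $\R^{n-1}$, and let the radius tend to infinity. We find that the kernels
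$$\int_{\R^{n-1}}K(x',x'',0)\,\chi_{\{|(x',x'')|>\epsilon\}}\,dx''$$
give operators that are bounded on $\Gamma_0$ uniformly in $\epsilon$. These kernels equal $c_nK_0(x')$ for $|x'|>\epsilon$, with $c_n>0$, and they are $O(1/\epsilon)$ elsewhere. This contradicts the choice of $\Gamma_0$.
\end{proof}

\section{The proof of Theorem \ref{comm}}

We combine the boundedness of the Cauchy integral with the contour argument that shows that operators satisfying Ritt's resolvent condition are power bounded \cite{NZ}. We may assume that $\|A'\|_\infty=1$.

Write $m=(A(x)-A(y))/(x-y)\in[-1,1]$. For $z\in\mathbb C\setminus[-1,1]$, let $R_z$ be the principal value operator with kernel
$$\frac1{(x-y)(z-m)}=\frac1{\gamma_z(x)-\gamma_z(y)},\qquad\text{where }\gamma_z(x)=zx-A(x).$$
Let $O$ be the open rhombus with vertices $\pm1$ and $\pm i/2$. Suppose that $z\notin O\cup\{\pm1\}$. Then the segment $z-[-1,1]$, which contains the values of $\gamma_z'$, lies in a sector with vertex $0$ and opening at most $\pi-\arctan\frac12$. Hence $\gamma_z$ parametrizes a rotated Lipschitz graph whose constant is absolutely bounded. Its speed is at least $\dist(z,[-1,1])$. By \cite{CMM} and a change of variables,
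$$\|R_z\|_{L^2\to L^2}\le\frac C{\dist(z,[-1,1])}\le\frac C{\min(|z-1|,|z+1|)}.$$

Let $\mathcal C_N$ be the boundary of $O\cup B(1,\frac1{2N})\cup B(-1,\frac1{2N})$. Cauchy's formula for $m^N$ gives
$$C_{A,N}=\frac1{2\pi i}\int_{\mathcal C_N}z^NR_z\,dz.$$
This is an identity of bilinear forms on $C^1_c(\R)$, where all integrals converge absolutely after antisymmetrization.

On the two circular arcs of $\mathcal C_N$ we have $|z|^N\le e$ and $\|R_z\|\le CN$, and their length is at most $C/N$. On the straight parts, put $t=\min(|z-1|,|z+1|)$. Then $t\geq1/(2N)$ and $|z|\le1-ct$. Therefore
$$\|C_{A,N}\|_{L^2\to L^2}\le C+C\int_{1/(2N)}^\infty e^{-cNt}\,\frac{dt}t\le C',$$
and the theorem is proved.\qed

\end{document}
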